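\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\p{{\mathbb P}}
\def\sb{\sigma\bar\sigma}
\def\hw{\hat\omega}

\begin{document}

\title{Exactness of the volume for Voisin's rational self-map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $V\subset\p^5$ be a smooth complex cubic and $X={\cal F}(V)$ its variety of lines. By \cite{BD}, $X$ is a holomorphic symplectic fourfold. We normalize its symplectic form $\sigma$ so that $\mu=\sigma^2\wedge\bar\sigma^2$ is a probability measure. Exactly one plane is tangent to $V$ along a general line $l$, and it cuts out a divisor $2l+l'$ on $V$. Voisin's map $f:X\dashrightarrow X$ sends $l$ to $l'$, and satisfies $f^*\sigma=-2\sigma$ \cite{V}. Thus $f^*\mu=16\mu$: the map has degree 16 and preserves $\mu$.

For general $V$, Amerik \cite{A} found that the dynamical degrees of $f$ are $7,31,28,16$. Her motivation was the expectation that a dominant dynamical degree forces equidistribution. When the topological degree dominates, the preimages of a generic point are indeed equidistributed \cite{BrDv,G}. This does not apply to $f$, since $16<28$. Moreover, the general conjectures concern the measure of maximal entropy, and say nothing about the orbits which are typical for $\mu$. What is known about these orbits is algebraic: they are Zariski dense when $X$ has Picard number one \cite{AC}. The map has also been used to produce Zariski dense sets of rational points \cite{AV}.

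Whether the volume of a Calabi--Yau manifold is ergodic for a given self-map is a delicate question; see \cite{T} for automorphisms of K3 surfaces. Ergodicity can fail because of Siegel discs \cite{McM} or Herman rings \cite{Cao}. For maps which come from complex tori, Fourier series give the answer. But $f$ is not of this kind: on a torus the ratio of the second dynamical degree to the first is an algebraic integer, whereas here it is $31/7$.

In this note we prove that {\it if $V$ contains no plane, then for every $h\in L^1(\mu)$ the averages over preimages
$$L^nh(y)=\frac1{16^n}\sum_{f^n(x)=y}h(x)$$
converge to $\int h\,d\mu$ in $L^1(\mu)$} (Theorem 10). In other words, $\mu$ is {\it exact}. In particular it is mixing and ergodic, and almost every orbit is equidistributed in $X$, hence dense in the classical topology. The hypothesis excludes only a divisor in the space of smooth cubics.

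We do not know whether $\mu$ has a zero Lyapunov exponent, so the usual Hopf argument is not available. We use only unstable discs. The symplectic form forces them to have dimension at least two, and to contain surfaces whose area grows faster than $7^m$. We show that such growth is automatically of order $31^m$, and that the images of any two families of such surfaces then meet on a set of positive volume. The reason is that the dominant eigenvector of $f^*$ has positive self-intersection.

The idea that invariant manifolds must meet for cohomological reasons goes back to Bedford, Lyubich and Smillie \cite{BLS}. The averaging of unstable discs in section 3 follows Pesin and Sinai \cite{PS}. The Green form of section 2 is that of \cite{BGS}, brought into dynamics by Dinh and Sibony \cite{DS}. The series for the potential of $f^m_*\omega$ is used on K3 surfaces in \cite{DDG}. The main new ingredient is Lemma 4, where the symplectic form turns this control of direct images of divisors into a control of direct images of curves.

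\

{\bf 1. The graph of the self-map}

\

From now on $V=\{F=0\}$ contains no plane. Let $S\subset X$ be the set of lines of the second kind, that is, those with a pencil of tangent planes. One has $\dim S\le2$ \cite{CG}. Let $\tilde X$ be the scheme of pairs $(l,P)$, where $P$ is a plane and $F|_P$ vanishes doubly along $l\subset P$. It is the zero scheme of a section of a rank 7 bundle on an 11-dimensional flag variety. The projection $\pi:\tilde X\to X$ is an isomorphism over $X\setminus S$ and has fibers $\p^1$ over $S$. So $\tilde X$ is an integral fourfold, and it varies in a flat family with $V$. The residual line defines a morphism $g:\tilde X\to X$, and $f=g\pi^{-1}$. Since $f^*\sigma=-2\sigma$, the map $f$ is a local biholomorphism on $X\setminus S$.

The finiteness of $g$ for general $V$ is indicated in \cite{A}. For special $V$ we need the following statement.

\medskip

{\bf Lemma 1:} {\it There is a finite set $B\subset X\setminus S$ of fixed points of $f$ such that the fibers of $g$ are finite over $X\setminus B$, and of dimension at most one over $B$.}

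\medskip

{\it Proof:} Choose coordinates $(x,y,z)$, $z\in\C^4$, such that $l'=\{z=0\}$. Then
$$F=x^2u+2xyv+y^2w+2xQ_1+2yQ_2+K,$$
where $u,v,w$ are linear, $Q_1,Q_2$ quadratic and $K$ cubic in $z$. The blow-up of $V$ along $l'$ is a conic bundle over $\p^3$. It is given by the ${\cal O}(1)$-valued quadratic form on ${\cal O}^2\oplus{\cal O}(-1)$ with matrix
$$\begin{pmatrix}u&v&Q_1\\ v&w&Q_2\\ Q_1&Q_2&K\end{pmatrix}.$$
This matrix never vanishes, as $V$ contains no plane, and $g^{-1}(l')$ is the locus where it has rank one. Near a point of this locus, the locus is defined by three equations. Their differential is the derivative of the form restricted to its kernel ${\cal K}$, a linear map $T\p^3\to S^2{\cal K}^*(1)$. Since the total space is smooth, the image is a system of binary quadrics without base point, so its dimension is at least two. Hence every positive-dimensional component $C$ of $g^{-1}(l')$ is a smooth curve, and its normal bundle $N$ embeds in $S^2{\cal K}^*(1)$ as a family of base point free pencils.

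Let $d$ be the degree and $p$ the genus of $C$. The quotient of ${\cal O}_C^2\oplus{\cal O}_C(-1)$ by ${\cal K}$ is a square root of ${\cal O}_C(1)$, so $\deg{\cal K}^*=3d/2$. As the pencils have no base point, the quotient map $S^2{\cal K}^*(1)\to M$ by $N$ is an everywhere nondegenerate quadratic form on ${\cal K}^*$ with values in $M(-1)$. Thus $\deg M=5d/2$ and $\deg N=15d/2-5d/2=5d$. Since $\deg N=4d+2p-2$, we get $d=2p-2$.

The curve $C$ lies on the quadric $q=uw-v^2=0$. The forms $u,v,w$ span a space of dimension at least two, because $V$ is smooth along $l'$. Suppose that the dimension is two. After a linear change of $x,y$, we may assume that $v=0$ and $C\subset\{u=0\}$. Then $C$ is a plane quartic on which $Q_1$ vanishes, so $u$ divides $Q_1$. Completing the square gives $F=x^2u+F'(y,z)$. The section of $V$ by $u=0$ is then a cone over a cubic surface, and contains a plane. This is excluded.

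So $q=0$ is a quadric cone. A smooth curve of even degree $2k$ on it is a complete intersection of genus $(k-1)^2$ (\cite{Ha}, exercise V.2.9). Therefore $k=3$, and $C=\{q=K_0=0\}$ for a cubic $K_0$ which does not vanish at the vertex. The cubics $wQ_1-vQ_2$ and $uQ_2-vQ_1$ vanish on $C$ and at the vertex. Hence they equal $qx_0$ and $qy_0$, for some linear forms $x_0,y_0$ in $z$. It follows that $Q_1=ux_0+vy_0$ and $Q_2=vx_0+wy_0$. Taking $x+x_0$, $y+y_0$ as new coordinates, we obtain
$$F=x^2u+2xyv+y^2w+K'(z).$$
The line $l'$ is of the first kind, and its tangent plane $u=v=w=0$ cuts out $3l'$. So $f(l')=l'$. Finally, $l'$ is determined by the involution $(x,y,z)\mapsto(-x,-y,z)$ of $V$, and $V$ has finitely many linear automorphisms \cite{MM}. $\square$

\medskip

Let $\Gamma_m\subset X\times X$ be the closure of the graph of $f^m$.

\medskip

{\bf Lemma 2:} {\it Let $\Gamma$ be either $\Gamma_m$ or the transpose of $\Gamma_1$, and let $Y\subsetneq X$ be Zariski closed. The pairs $(x,x')$ such that $(x,y)\in\Gamma_m$ and $(x',y)\in\Gamma$ for some $y\in Y$ form a set of dimension at most three.}

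\medskip

{\it Proof:} By Lemma 1, the operation $W\mapsto\pi(g^{-1}(W))$ preserves the class of finite subsets of $X\setminus B$, and also the class of subvarieties of dimension at most one. So the second projection of $\Gamma_m$ has finite fibers over $X\setminus B$, and fibers of dimension at most one over $B$. The triples $(x,x',y)$ with $y\in Y\setminus B$ are therefore finite over a proper subvariety of $\Gamma$. Those with $y\in B$ form a set of dimension at most two. $\square$

\medskip

As in \cite{A}, let $H$ be the Pl\"ucker class and $\Delta$ the class of the surface of lines in a hyperplane section. Let $H^2_0\subset H^2(X)$ be the primitive part. The eigenvalues below also appear in \cite{SV}, Proposition 21.7.

\medskip

{\bf Lemma 3:} {\it One has $f^*H=7H$, $f_*H=28H$, $f^*\Delta=31\Delta$ and $\Delta^2=27$. The orthogonal $\Delta^\perp\subset H^4(X)$ is the sum of the eigenspaces of $f^*$ for the eigenvalues $-14$ and $4$. The class $H^2-\frac53\Delta$ is an eigenvector with eigenvalue $4$.}

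\medskip

{\it Proof:} Since $\tilde X$ varies in a flat family over a connected base, we may take $V$ very general. Lemma 4 and Theorem 8 of \cite{A} give
$$\Delta^2=27,\quad f^*H=7H,\quad f^*\Delta=31\Delta,\quad f^*H^2=4H^2+45\Delta,\quad f^*H^3=28H^3.$$
This implies the last assertion and, as the Picard number is one, $f_*H=28H$. The Hodge structure $H^2_0$ is simple. The morphisms $g^*+2\pi^*$ and $\alpha\mapsto\alpha\Delta$ kill $\sigma$ (for the second, see \cite{A}, proof of Lemma 2), so they vanish on $H^2_0$. Thus $f^*(H\alpha)=-14H\alpha$ and $f^*(\alpha\alpha')=4\alpha\alpha'$ for $\alpha,\alpha'\in H^2_0$, and all these products are orthogonal to $\Delta$. They span a hyperplane, because $H^4(X)=S^2H^2(X)$. $\square$

\medskip

Fix a K\"ahler form $\omega$ in the class $H$. We write $\lesssim$ and $\asymp$ for inequalities up to constants independent of $m$. Let $s_1\ge\dots\ge s_4$ be the singular values of $Df^m$ at a point. Identifying tangent and cotangent spaces by $\sigma$, the inverse of $Df^m$ is $(-2)^{-m}$ times its transpose. So, uniformly on $X$,
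\begin{equation}\label{sing}
s_1s_4\asymp s_2s_3\asymp2^m;\qquad\hbox{in particular}\quad s_2^2\gtrsim2^m.
\end{equation}

\

{\bf 2. Intersections of direct images}

\

For a bounded form $\tau$, the forms $f^{m*}\tau$ and $f^m_*\tau$ are defined almost everywhere, the latter as a sum over the inverse branches. They have integrable coefficients. All wedge products of such forms are taken {\it pointwise}. ``Positive'' means strongly positive unless otherwise stated.

Call a real $(2,2)$-form $\tau$ {\it admissible} if the currents $\tau$, $d\tau$ and $dd^c\tau$ have $L^\infty$ coefficients. Let $\|\tau\|$ be the sum of the three $L^\infty$ norms. For admissible $\tau,\tau'$, put
$$M_m(\tau)=\int_Xf^m_*\tau\wedge\omega^2,\qquad I_m(\tau,\tau')=\int_Xf^m_*\tau\wedge f^m_*\tau'.$$
The second integral converges. Indeed, $I_m(\omega^2,\omega^2)$ is the integral of a smooth form over the closure of $\{f^m(x)=f^m(x')\}$, and it dominates the general case. The goal of this section is to find the asymptotics of $M_m$ and $I_m$.

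Let $Z$ be the blow-up of $X\times X$ along the diagonal, $E$ its exceptional divisor, and $\hw$ a K\"ahler form on $Z$. Let $\varphi\le-1$ be the logarithm of the norm of a section defining $E$, so that $dd^c\varphi=[E]-\theta$ with $\theta$ smooth. Let $\delta$ be the harmonic form representing the diagonal, pulled back to $Z$.

By \cite{F}, Proposition 6.7, the class of $\delta$ is the direct image from $E$ of the third Chern class of the tautological quotient bundle. This Chern class is a polynomial in $E$ and the Chern classes of $X$. So it is the restriction of the class of a closed real $(3,3)$-form $\eta$ on $Z$, which has degree one on the fibers $\p^3$ of $E$. Write $\delta=\theta\wedge\eta+dd^c\gamma$ with $\gamma$ smooth. Then
\begin{equation}\label{green}
\delta=[E]\wedge\eta+dd^cU,\qquad U=\gamma-\varphi\eta.
\end{equation}

Let $\Gamma$ be as in Lemma 2, let $\Gamma'$ be a desingularization, and let $a,b:\Gamma'\to X$ be the two projections. Put $T=b_*a^*\omega^2$; this is $f^m_*\omega^2$ or $f^*\omega^2$. Write $\sb$ for $\sigma\wedge\bar\sigma$. Let $N(T)$ be the mass of $T$ plus the supremum of the density of $\sb\wedge T$ with respect to $\mu$. This density is bounded:
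\begin{equation}\label{dens}
\sb\wedge f^m_*\omega^2=4^mf^m_*(\sb\wedge\omega^2)\lesssim4^m\mu,\qquad
\sb\wedge f^*\omega^2=\tfrac14f^*(\sb\wedge\omega^2)\lesssim\mu.
\end{equation}

{\bf Lemma 4:} {\it Denoting by $(x,y)$ a point of $X\times X$, one has}
$$\int_{Z\setminus E}(-\varphi)\,\hw^3\wedge(f^m_*\omega^3)(x)\wedge T(y)\lesssim7^mN(T).$$

{\it Proof:} Since $\sigma$ is nondegenerate, $\omega^3\lesssim\omega\wedge\sb$. By the projection formula,
$$f^m_*\omega^3\lesssim f^m_*(\omega\wedge\sb)=4^{-m}(f^m_*\omega)\wedge\sb.$$
By Lemma 3, $f_*\omega=28\omega+dd^ch$ with $h$ quasi-plurisubharmonic. Such a function is bounded above and lies in $L^5(\mu)$. Outside a hypersurface,
$$f^m_*\omega=28^m(\omega+dd^cG_m),\qquad G_m=\frac1{28}\sum_{j<m}\Big(\frac{16}{28}\Big)^jL^jh.$$
The function $G_m$ is bounded above, so it extends to an $\omega$-plurisubharmonic function on $X$. As $L$ has norm one on $L^5(\mu)$, the $G_m$ are bounded in $L^5(\mu)$.

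Put $\Xi=\hw^3\wedge\sb(x)\wedge T(y)$, a positive form of bidegree $(7,7)$. It suffices to prove that, for any $\omega$-plurisubharmonic function $G$,
$$\int(-\varphi)(\omega+dd^cG)(x)\wedge\Xi\lesssim(1+\|G\|_{L^5})N(T),$$
where the integral is over a Zariski open set on which all the forms are smooth. By \cite{BK}, $G$ is a decreasing limit of smooth $\omega$-plurisubharmonic functions, and these converge in $L^5$. The left side is lower semicontinuous along this sequence, as one sees by inserting compactly supported cut-off functions. So we may assume that $G$ is smooth.

The second projection $Z\to X$ is a submersion, and so is its restriction to $E$. On the smooth variety $Z\times_X\Gamma'$, replace $T$ by $a^*\omega^2$; then $\Xi$ becomes smooth and closed. The Poincar\'e--Lelong formula on this variety shows that our integral equals
$$\int(-\varphi)\,\omega(x)\wedge\Xi+\int G(x)\,\theta\wedge\Xi-k\int_XG\,\sb\wedge T,$$
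where $k$ is the volume of a fiber of $E$. The last term is $O(\|G\|_{L^1}N(T))$.

Three of the local coordinates on $Z$ are ratios of coordinates of $x-y$, and their differentials are $O({\rm dist}(x,y)^{-1})$. The other five have bounded differentials. So a smooth form on $Z$ has coefficients $O({\rm dist}(x,y)^{-6})$ on $X\times X$. In real dimension 8, this kernel, even multiplied by a logarithm, lies in $L^{5/4}$ as a function of $x$, uniformly in $y$. H\"older's inequality in $x$ then bounds the first two terms as required. $\square$

\medskip

We identify $H^{2,2}(X,{\mathbb R})$ with the space of real harmonic $(2,2)$-forms. Let $(\alpha_i)$ and $(\alpha_i^\vee)$ be bases which are dual for the intersection form. Put $v_m(\tau,\alpha)=\int f^m_*\tau\wedge\alpha$, and denote by $f^*[\alpha]$ the harmonic representative of $f^*\alpha$.

\medskip

{\bf Proposition 5:} {\it For admissible $\tau,\tau'$ and fixed harmonic $\alpha$,}
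\begin{align}
v_{m+1}(\tau,\alpha)&=v_m(\tau,f^*[\alpha])+O(7^m\|\tau\|),\label{rec}\\
I_m(\tau,\tau')&=\sum_iv_m(\tau,\alpha_i)\,v_m(\tau',\alpha_i^\vee)+O\big(7^mN(f^m_*\omega^2)\|\tau\|\|\tau'\|\big).\label{int}
\end{align}

{\it Proof:} By a partition of unity and convolution, $\tau$ is an almost everywhere limit of smooth real forms of norm $O(\|\tau\|)$, and likewise for $\tau'$. By dominated convergence, we may assume that both forms are smooth.

Let $\Gamma_m'$ be a desingularization of $\Gamma_m$, and let $\Gamma'$ be as above. Let $X^0\subset X$ be a dense Zariski open set over which both second projections are finite and \'etale. Choose a smooth projective modification $W$ of $\Gamma_m'\times\Gamma'$ on which the pair of second projections lifts to a morphism $e:W\to Z$. We may assume that, over $X^0\times X^0$, it is the fiber product with $Z$. Let $p:W\to X\times X$ be the pair of first projections, and put $\rho=\tau(x)\wedge\tau'(y)$. The Poincar\'e--Lelong formula on $W$ turns (\ref{green}) into
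$$\int_We^*\delta\wedge p^*\rho=\int_{e^*E}e^*\eta\wedge p^*\rho+\int_We^*U\wedge p^*dd^c\rho.$$

Put $\Theta=b_*a^*\tau'$. The left side is $\sum_iv_m(\tau,\alpha_i)\int\Theta\wedge\alpha_i^\vee$. Over $X^0$, the divisor $e^*E$ is a reduced $\p^3$-bundle over $\Gamma'_m\times_{X^0}\Gamma'$. As $\eta$ has degree one on the fibers, this part contributes $\int f^m_*\tau\wedge\Theta$. By Lemma 2, $p$ maps every other component of $e^*E$ to a set of dimension at most three, so $p^*\rho$ vanishes on it.

It remains to bound the last integral. View $dd^c\rho$ as a Hermitian form on $\Lambda^5(T_xX\oplus T_yX)$. It involves only the summands $\Lambda^3\otimes\Lambda^2$ and $\Lambda^2\otimes\Lambda^3$, on which the form
$$P=\omega^3(x)\wedge\omega^2(y)+\omega^2(x)\wedge\omega^3(y)$$
is positive definite. So, for a suitable constant $C$, the forms $C\|\tau\|\|\tau'\|P\pm dd^c\rho$ are weakly positive, and the forms $C(-\varphi)\hw^3\pm U$ are positive. The last integral is therefore
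$$O\Big(\|\tau\|\|\tau'\|\int_We^*(-\varphi\,\hw^3)\wedge p^*P\Big).$$
If $\tau'$ is closed, only the first summand of $P$ is needed. The integral corresponding to the first summand is that of Lemma 4.

Now take for $\Gamma$ the transpose of $\Gamma_1$, and $\tau'=\alpha$. Then $\Theta=f^*\alpha$, and we get (\ref{rec}). For $\Gamma=\Gamma_m$, the two summands of $P$ play symmetric roles, and we get (\ref{int}). $\square$

\medskip

{\bf Proposition 6:} {\it There is a linear functional $c$ on admissible forms, nonnegative on positive forms, such that}
\begin{align*}
M_m(\tau)&=c(\tau)\,31^m+O(7^m\|\tau\|),\\
I_m(\tau,\tau')&=\tfrac1{75}\,c(\tau)c(\tau')\,961^m+O(217^m\|\tau\|\|\tau'\|).
\end{align*}

{\it Proof:} Solve the recurrence (\ref{rec}) on the eigenspaces of Lemma 3. For a number $c(\tau)=O(\|\tau\|)$ we obtain
$$v_m(\tau,\Delta)=\tfrac35c(\tau)31^m+O(7^m\|\tau\|).$$
We also obtain $v_m(\tau,\alpha)=O(14^m\|\tau\|)$ for $\alpha\in\Delta^\perp$, and $v_m(\tau,\alpha)=O(7^m\|\tau\|)$ for $\alpha=H^2-\frac53\Delta$. Since $\omega^2$ is harmonic, this gives the first formula, and hence the positivity of $c$.

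For $\tau=\omega^2$, the first formula and (\ref{dens}) show that $N(f^m_*\omega^2)=O(31^m)$. Now use (\ref{int}), with a basis consisting of $\Delta$ and of elements of $\Delta^\perp$. The vector dual to $\Delta$ is $\Delta/27$. Since $14^2<7\cdot31=217$, the second formula follows. $\square$

\medskip

Thus $c(\tau)>0$ as soon as $M_m(\tau)$ grows faster than $7^m$. Here is a first case where this happens.

\medskip

{\bf Lemma 7:} {\it If $\beta\ge0$ is a nonzero smooth function, then $c(\beta\omega^2)>0$.}

\medskip

{\it Proof:} Put $y_m=\int\beta f^{m*}\omega\wedge\omega^3\asymp\int\beta s_1^2\,d\mu$. Write $f^*\omega=7\omega+dd^ch$, with $h$ integrable and smooth outside $S$. The identity
$$f^{(m+1)*}\omega=7f^{m*}\omega+dd^c(h\circ f^m)$$
holds outside a subvariety of codimension at least two, because $f$ is a local biholomorphism on $X\setminus S$. By Hartogs' theorem for pluriharmonic functions, it holds on $X$ in the sense of currents. As $\mu$ is invariant,
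$$y_{m+1}-7y_m=\int(h\circ f^m)\,dd^c\beta\wedge\omega^3=O(1).$$
So $y_m=y\,7^m+O(1)$ for some constant $y$. By (\ref{sing}), $y_m\gtrsim2^m$, and hence $y>0$. Using (\ref{sing}) again,
$$M_m(\beta\omega^2)\asymp\int\beta s_1^2s_2^2\,d\mu\gtrsim2^my_m\gtrsim14^m.$$
Proposition 6 concludes the proof. $\square$

\

{\bf 3. Unstable discs}

\

Let $\hat X$ be the space of two-sided orbits $\hat x=(x_j)$ avoiding $S$. Let $\hat f$ be the shift and $\hat\mu$ the invariant lift of $\mu$. Fix a finite atlas of $X$ made of relatively compact charts.

The \L ojasiewicz and Cauchy inequalities give an exponent $N_0$ with the following property. On a ball around $x$ of radius comparable to ${\rm dist}(x,S)^{N_0}$, the map $f$ is holomorphic, and its first two derivatives are $O({\rm dist}(x,S)^{-N_0})$. By (\ref{sing}), the same bound holds for $(Df)^{-1}$. As $\log{\rm dist}(\cdot,S)$ is $\mu$-integrable, these bounds vary subexponentially along almost every orbit, and Oseledets' theorem applies.

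Let $\chi_1\ge\dots\ge\chi_4$ be the Lyapunov exponents, and $u$ the number of positive ones. At this stage they may depend on $\hat x$. By (\ref{sing}),
$$\chi_1+\chi_4=\chi_2+\chi_3=\log2.$$
So $\chi_2\ge\frac12\log2$ and $u\ge2$. If $u\le3$, then $\chi_1\ge\log2$, and therefore
\begin{equation}\label{eight}
2(\chi_1+\chi_2)\ge\log8>\log7.
\end{equation}

We use Pesin's charts in the following standard form (see \cite{KM}, and \cite{DT} for meromorphic maps). Fix a small $\kappa>0$ and put $\varepsilon=\kappa/10$. For almost every $\hat x$ with $\chi_u>4\kappa$, there are coordinates $(\zeta,\zeta')\in\C^u\times\C^{4-u}$ centered at $x_0$ and a radius $0<r(\hat x)\le1$, depending measurably on $\hat x$, with these properties.

1) The coordinates are obtained from a chart of the atlas by an affine change. The norms of its linear part and of the inverse vary subexponentially along the orbit.

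2) One has $e^{-\varepsilon}\le r(\hat f\hat x)/r(\hat x)\le e^\varepsilon$.

3) The domain $\max(|\zeta|,|\zeta'|)<r(\hat x)$ avoids $S$. On it, in the coordinates attached to $\hat x$ and $\hat f\hat x$,
$$f(\zeta,\zeta')=(A\zeta,A'\zeta')+R(\zeta,\zeta'),\qquad\|A^{-1}\|\le e^{-3\kappa},\quad\|A'\|\le e^\varepsilon,\quad\|DR\|\le\varepsilon,$$
and $R$ vanishes to second order at the origin.

The first factor corresponds to the positive exponents, and the second to the negative and zero ones. The {\it slope} of a graph $\zeta'=w(\zeta)$ is $\sup\|Dw\|$.

\medskip

{\bf Lemma 8:} {\it Let $W$ be a $u$-dimensional linear disc of slope at most one through the origin, over $|\zeta|<r(\hat f^{-n}\hat x)$, in the chart of $\hat f^{-n}\hat x$. There is a holomorphic map $\psi:\{|\zeta|<r(\hat x)\}\to W$, with $\psi(0)=x_{-n}$, such that $f^n\psi(\zeta)=(\zeta,w(\zeta))$ is a graph of slope at most one in the chart of $\hat x$. The image of $\psi$ lies within $e^{-2\kappa n}$ of the origin of its chart. The ratio of the Jacobians of $\psi$ at any two points is bounded in terms of $\kappa$ only.}

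\medskip

{\it Proof:} Put $r_j=r(\hat f^j\hat x)$. Consider a graph of slope at most one through the origin over $|\zeta|<r_j$. On it, the first component of $f$ is a map $\zeta\mapsto A\zeta+R_1(\zeta,w(\zeta))$, which expands distances by at least $e^{3\kappa}-\varepsilon\ge e^{2\kappa}$. By the contraction principle, its image contains the ball $|\zeta|<r_{j+1}$. The new graph has slope at most $(e^\varepsilon+\varepsilon)e^{-2\kappa}\le1$. We define $\psi$ by composing the inverses of these maps for $-n\le j<0$.

The Jacobian of the $j$th map is $\det A\cdot\exp\ell_j(\zeta)$, where $\ell_j$ is holomorphic and bounded by one on $|\zeta|<r_j$. We evaluate it only at points with $|\zeta|\le e^{-2\kappa|j|}r_0\le e^{-\kappa|j|}r_j$. There, the Schwarz lemma gives $|\ell_j(\zeta)-\ell_j(0)|\le2e^{-\kappa|j|}$. These bounds are summable. $\square$

\medskip

{\bf Proposition 9:} {\it For every $a>0$ there is a constant $C$ with the following property. If $\Omega\subset X$ is open and $\mu(\Omega)\ge a$, then for every sufficiently large $n$ there is a positive admissible form $\tau$ such that}
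$$\|\tau\|\le C,\qquad|\tau|\le C\,L^n1_\Omega\ \hbox{ almost everywhere},\qquad c(\tau)\ge1/C.$$

{\it Proof:} In this proof constants may depend on $a$, but not on $\Omega$, $n$ or $m$.

\smallskip

1) {\it Choice of charts.} Choose $\kappa$, then $K$, and a set $\Lambda\subset\{\chi_u>4\kappa\}$ with $\hat\mu(\Lambda)>1-a/8$, such that the following holds on $\Lambda$. The affine changes of coordinates and their inverses have linear parts of norm at most $K$, and $r\ge1/K$. Moreover, if $u\le3$, then
\begin{equation}\label{growth}
\|\Lambda^2(Df^m|_P)\|^2\ge K^{-1}(15/2)^m
\end{equation}
for every $m\ge0$ and every $u$-plane $P\subset T_{x_0}X$ of slope at most one. This last condition can be met by (\ref{eight}). Indeed, projecting to the $\zeta$-coordinates shows that the left side is at least $e^{2(\chi_1+\chi_2)m-o(m)}$, uniformly in $P$.

Put $r_*=1/(10K)$. By compactness, we can cut $\Lambda$ into finitely many measurable cells, on each of which $u$ and the chart of the atlas are constant, and attach affine coordinates $(z,w)\in\C^u\times\C^{4-u}$ to each cell, so that the following holds. For every $\hat x$ in the cell, $|z(x_0)|<r_*$, and the change from Pesin's coordinates to $(z,w)$ has linear part within $1/10$ of the identity.

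Choose a compact $\Omega_0\subset\Omega$ with $\mu(\Omega_0)\ge a/2$. The orbits with $x_{-n}\in\Omega_0$, $\hat f^{-n}\hat x\in\Lambda$ and $\hat x\in\Lambda$ form a set of measure at least $a/4$. It has a subset ${\cal G}$, with $\hat\mu({\cal G})\gtrsim1$, on which $\hat f^{-n}\hat x$ lies in one fixed cell and $\hat x$ in another. These two cells have the same $u$. Denote their coordinates by $(z',w')$ and $(z,w)$ respectively.

\smallskip

2) {\it The discs.} Let $D\subset\C^u$ be the ball $|z|<3r_*$. Call a {\it disc over $t$} a holomorphic map $\psi$ from a neighborhood of $\bar D$ to $\Omega\cap\{w'=t\}$ such that:

-- the first $n$ points of the orbit of each $\psi(z)$ avoid $S$;

-- $f^n\psi(z)=(z,w(z))$, with $\|Dw\|<2$ on $\bar D$;

-- the Jacobian $J_\psi$ of $z'\circ\psi$ satisfies $|J_\psi(z_1)|<K'|J_\psi(z_2)|$ for $z_1,z_2\in\bar D$.

Here $K'$ is a large constant depending on $\kappa$. Discs are inverse branches of $(z\circ f^n,w')$. So the sets $\psi(D)$ are equal or disjoint, by analytic continuation, and their union $O\subset\Omega$ is open, by the inverse function theorem. For a measurable function $h\ge0$, a change of variables gives
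\begin{equation}\label{change}
\int dt\sum_{\psi\ {\rm over}\ t}\int_D|J_\psi|^2\,h\circ\psi\ d{\rm Leb}\asymp\int_Oh\,d\mu.
\end{equation}
(If $u=4$, there is no integration over $t$.)

Let $\hat x\in{\cal G}$. The plane $w'=w'(x_{-n})$ has slope at most one in the chart of $\hat f^{-n}\hat x$, so Lemma 8 applies to it. In the coordinates $(z,w)$, the resulting graph contains a graph of slope less than two over the ball of radius $9r_*$ centered at $z(x_0)$. This ball contains $\bar D$. For large $n$, depending only on $a$ and ${\rm dist}(\Omega_0,X\setminus\Omega)$, the preimage given by Lemma 8 lies in $\Omega$. Hence $x_{-n}$ lies on a disc, and (\ref{growth}) applies to the tangent plane of its image at $x_0$ when $u\le3$.

\smallskip

3) {\it The form.} Let $\beta\ge0$ be a smooth function on $D$, equal to one on $|z|\le r_*$ and supported in $|z|<2r_*$. Define a positive current $\tau_0$ of bidimension $(u,u)$ by
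$$\langle\tau_0,\xi\rangle=\int dt\sum_{\psi\ {\rm over}\ t}\int_D\beta\,|J_\psi|^2\,(f^n\psi)^*\xi.$$
By Cauchy's estimates, the first two derivatives of $\beta|J_\psi|^2$ are $O(|J_\psi|^2)$. Apply Stokes' formula on each disc, and then (\ref{change}). We find that the values of $\tau_0$, $d\tau_0$ and $dd^c\tau_0$ on a test form $\xi$ are
$$O\Big(\int_O|\xi|\circ f^n\,d\mu\Big)=O\Big(\int_X|\xi|\,L^n1_\Omega\,d\mu\Big).$$
So these three currents are forms with coefficients $O(L^n1_\Omega)$, and $L^n1_\Omega\le1$. The form $\tau=\tau_0\wedge\omega^{u-2}$ is therefore positive and admissible, and satisfies the first two inequalities.

\smallskip

4) {\it Growth.} Suppose that $u\le3$. On a $u$-plane $P$, the form $\omega^{u-2}\wedge f^{m*}\omega^2$ is comparable to $\|\Lambda^2(Df^m|_P)\|^2$ times the volume form of $P$. In (\ref{change}), keep only the points $x_{-n}$ with $\hat x\in{\cal G}$. By (\ref{growth}),
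$$M_m(\tau)\gtrsim(15/2)^m\,\hat\mu({\cal G})\gtrsim(15/2)^m$$
for all $m$. Comparing with Proposition 6 for one sufficiently large fixed $m$, we obtain $c(\tau)\gtrsim1$.

If $u=4$, then $\tau_0$ is a nonnegative function with bounded Lipschitz constant, and $\int\tau_0\,d\mu\gtrsim\hat\mu({\cal G})\gtrsim1$. So $\tau_0$ is bounded below by a fixed positive constant on some ball of fixed radius. Hence it dominates one of finitely many nonzero smooth functions $\beta_i\ge0$, which can be chosen in advance. By Lemma 7, $c(\tau)\ge\min_ic(\beta_i\omega^2)>0$. $\square$

\

{\bf 4. Exactness of the volume}

\

We can now put the two previous sections together. Let ${\cal B}$ be the Borel $\sigma$-algebra of $X$; sets are considered modulo $\mu$-null sets.

\medskip

{\bf Theorem 10:} {\it Let $V\subset\p^5$ be a smooth cubic containing no plane. Then the volume $\mu$ is exact for Voisin's map: every set in $\bigcap_nf^{-n}{\cal B}$ has measure $0$ or $1$. Equivalently, $L^nh\to\int h\,d\mu$ in $L^1(\mu)$ for every $h\in L^1(\mu)$.}

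\medskip

{\it Proof:} The function $(L^nh)\circ f^n$ is the conditional expectation of $h$ with respect to $f^{-n}{\cal B}$. So the two statements are equivalent, by the reverse martingale theorem.

Suppose that $A=f^{-n}(A_n)$ for every $n$, and that $a=\min(\mu(A),1-\mu(A))$ is positive. Then $A_n=f^{-m}(A_{n+m})$ for all $n,m$. Let $C$ be the constant which Proposition 9 attaches to $a$. By Proposition 6, we can fix $m$ such that
\begin{equation}\label{one}
I_m(\tau,\tau')\ge1
\end{equation}
for all admissible $\tau,\tau'$ with $\|\tau\|,\|\tau'\|\le C$ and $c(\tau),c(\tau')\ge1/C$.

Given $\epsilon>0$, choose open sets $\Omega\supset A$ and $\Omega'\supset X\setminus A$ with $\mu(\Omega\setminus A)<\epsilon$ and $\mu(\Omega'\cap A)<\epsilon$. Take $n$ large enough for both, and let $\tau,\tau'$ be the forms given by Proposition 9. Put
$$\tau_1=1_{A_n}\tau,\qquad\tau_1'=1_{X\setminus A_n}\tau'.$$
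The form $f^m_*\tau_1$ vanishes outside $A_{n+m}$, and $f^m_*\tau_1'$ vanishes on $A_{n+m}$. So $I_m(\tau_1,\tau_1')=0$; the integral $I_m$ makes sense for all bounded forms. On the other hand,
$$\int|\tau-\tau_1|\,d\mu\le C\int_{X\setminus A_n}L^n1_\Omega\,d\mu=C\mu(\Omega\setminus A)<C\epsilon,$$
and similarly for $\tau'-\tau_1'$.

Define $k_m\in L^1(\mu)$ by $k_m\mu=\omega^2\wedge f^{m*}f^m_*\omega^2$. For bounded real $(2,2)$-forms $\rho,\rho'$,
$$|I_m(\rho,\rho')|\lesssim\|\rho'\|_{L^\infty}\int|\rho|\,k_m\,d\mu.$$
The forms $\tau-\tau_1$ and $\tau'-\tau_1'$ are bounded by $C$ and tend to zero in $L^1$ with $\epsilon$, while $k_m$ is fixed. Therefore
$$I_m(\tau,\tau')=I_m(\tau-\tau_1,\tau')+I_m(\tau_1,\tau'-\tau_1')$$
tends to zero with $\epsilon$. This contradicts (\ref{one}). $\square$

\medskip

{\bf Corollary 11:} {\it Under the same hypothesis:

a) $\mu$ is mixing, and the orbit of almost every line is equidistributed with respect to $\mu$;

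b) $\mu(f^n(\Omega))\to1$ for every nonempty open set $\Omega\subset X$;

c) a Borel set of lines which is a union of classes for rational equivalence in $CH_1(V)\otimes\Q$ has measure $0$ or $1$.}

\medskip

{\it Proof:} For a), use the identity $\int h\cdot(h'\circ f^n)\,d\mu=\int L^nh\cdot h'\,d\mu$ and Birkhoff's theorem. For b), the function $L^n1_\Omega$ vanishes outside $f^n(\Omega)$ and tends to $\mu(\Omega)>0$ in measure. For c), the class $2[l]+[f(l)]$ is that of a plane section, so it does not depend on $l$. Two lines with the same image under $f^n$ thus have the same class in $CH_1(V)\otimes\Q$. The indicator $h$ of the set therefore satisfies $(L^nh)\circ f^n=h$ for every $n$, and so it is constant almost everywhere. $\square$

\medskip

{\bf Remark 12:} The argument gives no rate of mixing, since the measure of the set $\Lambda$ is not controlled in terms of $K$. It shows that the Lyapunov exponents are constant almost everywhere, but does not decide whether $\chi_3$ or $\chi_4$ vanishes. It also leaves open the case of a cubic containing a plane. The lines in that plane then form a surface along which the residual line is undefined, and Lemmas 1--3 would have to be replaced.

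\end{document}
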